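\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sW}{\mathsf W}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Hyperbolicity and stable manifolds]{Renormalization of circle maps with a break: hyperbolicity for all break sizes and regularity of stable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
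We prove that the full renormalization horseshoe of circle homeomorphisms with one break is uniformly hyperbolic for every size of the break, both in the M\"obius family and in a Banach manifold of analytic pairs. The conjugacy classes of analytic maps, which are its stable manifolds, are $C^\infty$ hypersurfaces for all irrational rotation numbers. They are analytic for almost every rotation number, and nowhere analytic for a generic one.
\end{abstract}

\maketitle

\section{Preliminaries}

\subsection*{Pairs and their renormalization.}
A {\it pair} $\zeta=(\eta,\xi)$ consists of $C^2$ maps $\eta:[-1,0]\to\RR$ and $\xi:[0,a]\to\RR$ with positive derivatives, such that $a>0$, $\eta(-1)\le0$, and
\begin{equation}\label{pair}
\eta(0)=a,\quad \xi(0)=-1,\quad \eta(-1)=\xi(a),\quad
\frac{\eta'(0)\,\xi'(a)}{\xi'(0)\,\eta'(-1)}=c^2 .
\end{equation}
The last equality defines the {\it break size} $c>0$. If $f$ is a lift of a circle homeomorphism which is smooth except for a break at $0$, and $f(0)\in(0,1)$, then $(f|_{[-1,0]},\,z\mapsto z-1)$ is a pair with $c^2=f'(0-)/f'(0+)$. Conversely, the first return map of a pair to $[-1,0]$ is a circle homeomorphism. We write $\rho(\zeta)$ for its rotation number.

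Put $x_j=\eta^j(-1)$. The {\it height} $r$ of $\zeta$ is defined by $x_r\le0<x_{r+1}$. If it exists and $x_r<0$, the {\it renormalization} $\cR\zeta=(\hat\eta,\hat\xi)$ is the pair
\begin{equation}\label{ren}
\hat\eta(z)=-\frac{\eta^r\circ\xi(-az)}a,\quad \hat\xi(z)=-\frac{\eta(-az)}a,\quad\text{with }\hat a=-\frac{x_r}a,\ \ \hat c=\frac1c .
\end{equation}
A hat will always refer to $\cR\zeta$, and a subscript $n$ to the pair $\zeta_n=\cR^n\zeta$ of {\it level} $n$. Thus $c_n=c^{(-1)^n}$, and $\rho(\zeta)$ is the continued fraction $[r_0,r_1,\dots]$. Its denominators are $q_{-1}=0$, $q_0=1$, $q_{n+1}=r_nq_n+q_{n-1}$. Define words in the letters $\eta,\xi$ by
$$P_{-1}=\xi,\quad P_0=\eta,\quad P_{n+1}=P_n^{r_n}\circ P_{n-1},\qquad\text{and set } t_n=P_n(0).$$
Then $z\mapsto-t_{n-1}z$ conjugates $\zeta_n$ to $(P_n,P_{n-1})$, and $a_n=-t_n/t_{n-1}$.

The letter $C$ stands for positive constants which may change from line to line, and $A\asymp B$ means $C^{-1}B\le A\le CB$.

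\subsection*{Branches and real bounds.}
The {\it one-step branches} of $\zeta$ are the map $z\mapsto-az$ from $[-1,0]$ onto $[0,a]$, the same map from $[0,\hat a]$ onto $[x_r,0]$, and the maps
$$\phi_j(z)=\eta^j\circ\xi(-az),\qquad \phi_j:[-1,0]\to[x_j,x_{j+1}],\quad 0\le j<r.$$
An {\it $n$-step branch} is a composition of one-step branches of $\zeta_0,\dots,\zeta_{n-1}$. Equivalently, it is $z\mapsto-t_{n-1}z$ followed by a proper, possibly empty, initial part of $P_n$ or $P_{n-1}$. The images of the $n$-step branches form the $n$-th dynamical partition. Exactly $q_n$ of these branches go from $[-1,0]$ into $[-1,0]$, one for each letter $\eta$ in $P_n$. Summing over these, we set
$$\Lambda_n(\zeta)=\sum_\phi\frac1{|\phi([-1,0])|}.$$
The Cauchy--Schwarz inequality gives $\Lambda_n\ge q_n^2$.

We say that $\zeta$ is {\it $B$-bounded} if $a$, $|\log\eta'|$, $|\log\xi'|$, $|\eta''|$ and $|\xi''|$ are at most $B$. The branches of such a pair have bounded distortion, because their images have disjoint interiors. Moreover,
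\begin{equation}\label{twostep}
a\hat a=|x_r|\le\min(1-a/C,\ Ca)\le\lambda(B)<1 .
\end{equation}
We use the classical Denjoy estimates in the following form (see \cite[Ch.~VI]{He}, \cite{SK}, \cite{KK}).

\begin{prop}\label{real}
For every $B$ there are $C$ and $\lambda<1$ with the following property. If $\zeta$ is $B$-bounded and $\rho(\zeta)$ is irrational, then all $\zeta_n$ are $C$-bounded, and the $n$-step branches defined at any point $x$ satisfy
$$|\phi'(x)|\le C\lambda^n,\qquad \sum_\phi|\phi'(x)|\le C.$$
\end{prop}

In particular $t_n\to0$. This yields a comparison principle.

\begin{prop}\label{compare}
Let $\zeta$ be a pair with an irrational rotation number. Let $\tilde\zeta$ be a pair with the same rotation number, or a conjugate of such a pair by an increasing linear map. Suppose that $\tilde\eta,\tilde\xi$ extend as increasing maps, with $\tilde\eta'\le B$, to intervals containing the domains of $\eta,\xi$. Then, on these domains,
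$$\min(\tilde\eta-\eta)\le B\max(\xi-\tilde\xi)^+\quad\text{and}\quad\min(\eta-\tilde\eta)\le B\max(\tilde\xi-\xi)^+ .$$
\end{prop}

\begin{proof}
Suppose the first inequality fails by $d>0$. Follow the two orbits of $0$ along $P_n$. Each letter $\xi$ is followed by $\eta$, so by induction the $\tilde\zeta$-orbit is ahead by at least $d$ after every letter $\eta$. Hence $\tilde t_n-t_n\ge d$ for all $n\ge0$, which is impossible. The second inequality is symmetric.
\end{proof}

\subsection*{M\"obius pairs.}
Renormalization preserves the family of pairs
$$F(z)=\frac{a+cz}{1-vz},\qquad G(z)=\frac{z-c}{c-uz},\qquad\text{where } v+au=c-1,$$
and this family attracts the renormalizations of all $C^{2+\eps}$ maps with a break \cite{KV,KK}. It is usually parametrized by $(a,v)$. We use instead the coordinates $(a,\kappa)$ given by
$$u=(c-1)\kappa,\qquad v=(c-1)(1-a\kappa),$$
and work in the rectangle
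$$Q_c=\{0\le a\le c,\ 0\le\kappa\le1/c\}.$$
Up to a constant factor, $\kappa$ is one of the variables used in \cite{KT}. We let $L_{c,\rho}$ be the set of pairs in $Q_c$ with rotation number $\rho$.

\section{Previous results and the statement of the main theorems}

The horseshoe was constructed by Khanin and Teplinsky.

\begin{thm}[\cite{KT}]\label{KT}
For each $c>1$ there is a set $\cA_c$ of M\"obius pairs with $0\le v\le c-1$ such that $\cR^2\cA_c=\cA_c$, and the sequence of heights conjugates $\cR^2|_{\cA_c}$ to the square of the shift on $\NN^\ZZ$. It attracts the $\cR^2$-orbit of every M\"obius pair with break size $c$ and an irrational rotation number exponentially fast.
\end{thm}

We set $\cA_{1/c}=\cR\cA_c$. Khanin and Koci\'c \cite{KKo2} extended the exponential convergence to $C^{2+\eps}$ maps with any irrational rotation number. Khanin and Yampolsky \cite{KY} proved that $\cA_c$ is uniformly hyperbolic within the M\"obius family when $c\in(1/2,2)\setminus\{1\}$, and conjectured the same for all $c\ne1$.

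In infinite dimensions, Goncharuk, Gorbovickis and Yampolsky \cite{GGY} obtained hyperbolicity and analytic stable manifolds for analytic maps with any number of small breaks and rotation numbers of bounded type. They announce forthcoming work on one break and general irrational rotation numbers, which we have not seen.

We treat one break of any size and all irrational rotation numbers. The first theorem contains the conjecture of \cite{KY} and identifies the rates.

\begin{thm}\label{thmA}
Let $c\ne1$. Over $\cA_c\cup\cA_{1/c}$ the tangent plane of the M\"obius family has a $D\cR$-invariant splitting $E^u\oplus E^s$ such that, in the coordinates $(a,\kappa)$, the angle is bounded below and
$$\|D\cR^n|_{E^u_\zeta}\|\asymp\|D\cR^n|_{E^s_\zeta}\|^{-1}\asymp\Lambda_n(\zeta)\ge q_n^2 .$$
The constants are uniform for $c$ in compact subsets of $(0,\infty)$. The splitting is also uniformly expanded and contracted in the coordinates $(a,v)$. For every irrational $\rho$, the set $L_{c,\rho}$ is the graph of an analytic function of $\kappa\in[0,1/c]$.
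\end{thm}

Let $\cB_c$ be the real Banach manifold of pairs with break size $c$ which are close to $Q_c$ and holomorphic in the $\delta$-neighborhoods of $[-1,0]$ and $[0,c]$. Its chart is described in \S\ref{sec-an}.

\begin{thm}\label{thmB}
For every $c\neq1$ and every small $\delta>0$ there is an even $N$ such that $\cR^N$ is an analytic map from a neighborhood of $\cA_c$ in $\cB_c$ to $\cB_c$. The whole set $\cA_c$ is uniformly hyperbolic for this map. The unstable bundle is the line field $E^u$, and the stable bundle has codimension one.
\end{thm}

The horseshoe is not compact, and the neighborhood in this theorem does not have uniform size. The usual stable manifold theorem therefore does not describe the conjugacy classes, and their regularity turns out to depend on arithmetic.

Call a family of pairs $\zeta_{t,s}$ {\it monotone analytic} if its maps extend holomorphically to fixed neighborhoods of their intervals, depend analytically on $t\in\RR$ and on a parameter $s$ in a real Banach space, and satisfy $\partial_t\eta>0$ and $\partial_t\xi=0$. The break size may vary, but must differ from $1$. The manifold $\cB_c$ is such a family, with $t=a$.

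\begin{thm}\label{thmC}
Let $\zeta_{t,s}$ be a monotone analytic family, and let $\rho=\rho(\zeta_{t_0,s_0})=[r_0,r_1,\dots]$ be irrational. Near $(t_0,s_0)$, the set $\{\rho(\zeta_{t,s})=\rho\}$ is the graph of a $C^\infty$ function $t=T_\rho(s)$. This function is analytic if
\begin{equation}\label{arith}
\log r_n=o(n)\quad\text{along the levels $n$ with }c_n<1 .
\end{equation}
In $\cB_c$, these hypersurfaces are tangent to the stable bundle of $\cA_c$.
\end{thm}

Condition \eqref{arith} holds for almost every $\rho$, and it leaves every other height unrestricted. It resembles the condition for $C^1$ rigidity in \cite{KKM}. For analytic diffeomorphisms, the corresponding analyticity result holds under Herman's condition \cite{Ri}; see also \cite{GY}.

One might hope for analyticity for all irrational $\rho$, as in the M\"obius family. This is false. Fix an open disc $D\supset[-1,0]$ centered on $\RR$. Let $\cE_c$ be the set of real-symmetric $f$, holomorphic in $D$ and continuous in $\overline D$, with
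\begin{equation}\label{E}
f(0)=f(-1)+1,\qquad f'(0)=c^2f'(-1),\qquad f'>0\text{ on }[-1,0].
\end{equation}
This is an open convex subset of a separable affine Banach space. Its elements define lifts of circle maps with a break of size $c$. Let $T_\rho(f)$ be the number $t$ for which $f+t$ has rotation number $\rho$. By Theorem~\ref{thmC}, $T_\rho$ is $C^\infty$ for every irrational $\rho\in(0,1)$.

\begin{thm}\label{thmD}
For every $c\ne1$ there is a residual set of irrational $\rho\in(0,1)$ for which $T_\rho:\cE_c\to\RR$ is not analytic at any point.
\end{thm}

We do not claim that \eqref{arith} is necessary for analyticity, and we do not treat families of finite smoothness.

\section{Expansion of renormalization}\label{sec-exp}

In this section all pairs are M\"obius. The estimates in the coordinates $(a,\kappa)$ are uniform for $c$ in a compact subset of $(0,\infty)$, which may contain $1$.

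\subsection*{A monotone direction for every break size.}
On $Q_c$, the numbers $1+v$ and $c(1-u)$ lie between $1$ and $c$, and $c+av$ lies between $c$ and $c^2$. Hence $F$ and $G$ are non-degenerate, and have no poles on $[-1,0]$ and $[0,c]$ respectively, even when $a=0$. By compactness, the pairs in $Q_c$ are uniformly bounded.

\begin{prop}\label{basic}
On $Q_c$ we have $\partial_aG=0$, and $\partial_aF\asymp1$ on $[-1,0]$. Renormalization sends the renormalizable points of $Q_c$ to $Q_{1/c}$, with
\begin{equation}\label{kappa}
\hat\kappa=a(1-a\kappa).
\end{equation}
Moreover, $\det D\cR^n\asymp1$ uniformly in $n$.
\end{prop}

\begin{proof}
The map $G$ does not depend on $a$, and
$$\partial_aF(z)=\frac{1-(c-1)z-cuz^2}{(1-vz)^2}.$$
If $c\ge1$, the numerator is concave and equals $1$ at $z=0$ and $c(1-u)\ge1$ at $z=-1$. If $c<1$, then $u\le0$ and the numerator is at least $c$.

Since $\hat\xi(z)=(cz-1)/(1+avz)$, we have $\hat u=-av/c$, which is \eqref{kappa}. Thus $\hat\kappa\in[0,c]$. Also $x_r>F^{-1}(0)=-a/c$, so $\hat a<1/c$.

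Put $p=av=(c-1)\hat\kappa$. Then $\hat a=M^r(1/a)$, where $M(y)=(cy-1)/(1+py)$. The polynomial $K(y)=1-(c-1)y+py^2$ satisfies $K\circ M=M'K$. The map $(a,\kappa)\mapsto(1/a,\hat\kappa)$ has Jacobian $1$. Hence
$$\det D\cR=\frac{K(\hat a)}{K(1/a)}=\frac{1-u_2}{1-u_0},\qquad\text{where }u_2=(c-1)\hat a(1-\hat a\hat\kappa).$$
The product of these factors along an orbit telescopes.
\end{proof}

The last statement reflects the invariant symplectic form of Ghazouani and Khanin \cite{GhK}. Formula \eqref{kappa} gives $\hat\kappa\in[0,c]$ whenever $v$ is between $0$ and $c-1$. Consequently $\cA_c\subset Q_c$ for all $c\ne1$.

\subsection*{The rates.}
Bounded distortion, the estimate $x_1-x_0\asymp a$, and the Fibonacci lower bound for $q_k$ give
\begin{equation}\label{super}
\Lambda_{n+k}(\zeta)\ge\frac{\Lambda_n(\zeta)\Lambda_k(\zeta_n)}C,\qquad \Lambda_1\ge\frac1{Ca},\qquad \Lambda_k\ge\frac{(5/2)^k}C .
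\end{equation}
As in \cite{KY}, expansion comes from a variation which increases the maps. Estimating a parameter derivative by a sum of inverse lengths is a familiar device in circle dynamics, cf.\ \cite{GS}.

\begin{prop}\label{expand}
Let $\zeta\in Q_c$ be $n$ times renormalizable, and let $(X_n,Y_n)=D\cR^n\partial_a$. Then $|X_n|\asymp\Lambda_n$ and $|Y_n|\le C\Lambda_n$. Furthermore, any variation $\dot\eta$ of $\eta$ which fixes $a$ changes $\hat a$ at a rate of at most $C\Lambda_1\sup|\dot\eta|$.
\end{prop}

\begin{proof}
For a variation of $\eta$ alone, the chain rule gives
$$\dot t_n=|t_{n-1}|\,\eta_n'(0)\sum_\phi\frac{\dot\eta(\phi(0))}{\eta'(\phi(0))\,|\phi'(0)|},$$
where the sum is over the branches in the definition of $\Lambda_n$. The case $n=1$ proves the last claim. For the variation $\partial_a$ we get $\dot t_n\asymp|t_{n-1}|\Lambda_n$, and in particular $\dot t_n>0$. Therefore, for $n\geq1$,
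$$|X_n|=\frac{\dot t_n+a_n\dot t_{n-1}}{|t_{n-1}|}\asymp\Lambda_n+\frac{a_n}{a_{n-1}}\Lambda_{n-1}\asymp\Lambda_n$$
by \eqref{super}. Finally, $Y_0=0$ and $Y_{k+1}=(1-2a_k\kappa_k)X_k-a_k^2Y_k$. By \eqref{twostep} and \eqref{super}, $|Y_n|\le C\max_{k<n}|X_k|\le C\Lambda_n$.
\end{proof}

\begin{prop}\label{contract}
Let $\zeta\in Q_c$ be $N$ times renormalizable, $N\le\infty$. There is a vector $e=\partial_\kappa-m\partial_a$ with $|m|\le C$ such that $\|D\cR^ne\|\asymp1/\Lambda_n$ for all finite $n\le N$. If $N<\infty$, it spans the kernel of $da_N$. If $N=\infty$, it spans the line $E^s$ of vectors with bounded forward orbits.
\end{prop}

\begin{proof}
Write $(X'_n,Y'_n)=D\cR^n\partial_\kappa$, $m_n=X_n'/X_n$ and $J_n=\det D\cR^n$. Then $X_nX'_{n+1}-X'_nX_{n+1}=J_n\,\partial_\kappa\hat a(\zeta_n)$. Proposition~\ref{expand} and \eqref{super} give
$$|m_{n+1}-m_n|\le\frac{C\Lambda_1(\zeta_n)}{\Lambda_n\Lambda_{n+1}}\le\frac C{\Lambda_n^2}.$$
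Put $m=m_N$, or $m=\lim m_n$ if $N=\infty$. Then $|m-m_n|\le C\Lambda_n^{-2}$, and $|m|\le C$ since $m_0=0$. Hence the vector
$$D\cR^ne=(m_n-m)(X_n,Y_n)+(0,J_n/X_n)$$
has length $O(1/\Lambda_n)$. The lower bound follows from $J_n\asymp1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}, except for the claim about $L_{c,\rho}$]
A point $\zeta$ of the horseshoe has a backward orbit $(\zeta_{-k})$. Let $e_k$ be the unit vector in the direction of $D\cR^k(\zeta_{-k})\partial_a$. For $n\ge-k$ we have
$$\|D\cR^ne_k\|\asymp\Lambda_{k+n}(\zeta_{-k})/\Lambda_k(\zeta_{-k}).$$
By \eqref{super}, a limit point $e^u$ of $(e_k)$ satisfies $\|D\cR^ne^u\|\ge\Lambda_n/C$ for $n\ge0$, and its backward iterates tend to zero. Since the Jacobians are comparable to $1$, only one line has the latter property. So the line field $E^u=\RR e^u$ is invariant. Expanding $e^u$ in the basis $\partial_a,e$ gives the upper bound $C\Lambda_n$. It also shows that the coefficient of $\partial_a$ is bounded away from zero, which bounds the angle.

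For fixed $c\ne1$, the norm in the coordinates $(a,v)$ is comparable to $|\dot a|+a|\dot\kappa|$. On $E^u$ we have $|\dot\kappa|\le C|\dot a|$, so the two norms are comparable there. On $E^s$, the new norm of $D\cR^n$ is at most $C/(a\Lambda_n)\le C/\Lambda_{n-1}(\zeta_1)$.
\end{proof}

\begin{rem}
At $c=1$ our map is $(a,\kappa)\mapsto(1/a-r,\ a-a^2\kappa)$, a model of the natural extension of the Gauss map, and $\Lambda_n\asymp q_n^2$. The multiplier of the golden mean orbit is continuous at $c=1$. So the exponent in $q_n^2$ cannot be replaced by a larger one valid for all $c\neq1$.
\end{rem}

\subsection*{Two consequences.}

\begin{prop}\label{curves}
For irrational $\rho$, the set $L_{c,\rho}$ is a graph $a=\psi_{c,\rho}(\kappa)$ over $[0,1/c]$. Any two of its points satisfy $|\cR^n\zeta-\cR^n\tilde\zeta|\le Cq_n^{-2}|\kappa-\tilde\kappa|$.
\end{prop}

\begin{proof}
As $a$ goes from $0$ to $c$, the rotation number goes continuously from $0$ to $1$. By Propositions~\ref{compare} and~\ref{basic}, it takes the value $\rho$ once.

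Consider the points of $Q_c$ which share the first $N$ heights with $\zeta$ and have $0<a_N<c_N$. They form a relatively open set. As one approaches its relative boundary, $a_N$ accumulates only on $0$ and $c_N$. Indeed, a fixed height $r_k$ bounds $a_k$ from below, and $0<a_{k+1}<c_{k+1}$ makes the inequalities defining $r_k$ strict and forces $a_k<c_k$.

By Proposition~\ref{contract}, the level curve of $a_N$ through $\zeta$ is therefore a graph over all of $[0,1/c]$. Along it, $\cR^n$ is $Cq_n^{-2}$-Lipschitz in $\kappa$ for $n\le N$. As $N\to\infty$, the point of this curve over $\tilde\kappa$ tends to $\tilde\zeta$, by continuity of the rotation number.
\end{proof}

\begin{prop}\label{linear}
Let $\zeta\in Q_c$ have an irrational rotation number, and let $N\le\infty$ and $\theta\in[1/2,1]$. For $0\le n<N$, consider the equations
\begin{equation}\label{lin}
\begin{split}
\dot a_n&=\frac{\dot a_{n+1}-\partial_\kappa\hat a(\zeta_n)\,\dot\kappa_n}{\partial_a\hat a(\zeta_n)}+g_n,\\
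\dot\kappa_{n+1}&=(1-2a_n\kappa_n)\dot a_n-a_n^2\dot\kappa_n+h_n ,
\end{split}
\end{equation}
where $|g_n|,|h_n|\le\theta^n$. Prescribe $\dot\kappa_0$ with $|\dot\kappa_0|\le1$ and, if $N<\infty$, prescribe $\dot a_N$ with $|\dot a_N|\le\theta^N$. Then there is a unique bounded solution, and $|\dot a_n|+|\dot\kappa_n|\le C\theta^n$.
\end{prop}

\begin{proof}
Let $e^{(n)}=\partial_\kappa-m^{(n)}\partial_a$ be the vector of Proposition~\ref{contract} for $\zeta_n$ and $N-n$. Then $D\cR\,e^{(n)}=\mu_ne^{(n+1)}$, with $|\mu_n\cdots\mu_{n+k-1}|\asymp1/\Lambda_k(\zeta_n)$. Put $\gamma_n=\det D\cR(\zeta_n)/\mu_n$, and note that $|\gamma_n|\asymp|\partial_a\hat a(\zeta_n)|$. In terms of $Z_n=\dot a_n+m^{(n)}\dot\kappa_n$, the system becomes triangular:
$$Z_n=\gamma_n^{-1}Z_{n+1}+O(|g_n|+|h_n|),\qquad \dot\kappa_{n+1}=\mu_n\dot\kappa_n+(1-2a_n\kappa_n)Z_n+h_n .$$
Here $Z_N=\dot a_N$ if $N<\infty$. Solve the first equation backward and the second forward. The resulting sums are $O(\theta^n)$ by \eqref{super}.
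\end{proof}

\section{Renormalization of analytic pairs}\label{sec-an}

From now on, $c$ stays in a compact subset of $(0,\infty)\setminus\{1\}$, or in a small complex neighborhood of such a set.

\subsection*{Coordinates.}
Let $S=(S\eta,S\xi)$ be the Schwarzian derivatives of a pair, and let $\|S\|$ be the supremum norm on the domain under consideration. Define $\kappa$ and $\nu$ by requiring that $\xi$ have the same $2$-jet at $0$ as the second map of the pair
\begin{equation}\label{osc}
\left(\frac{a+c(1-a\nu)z}{1-vz},\ \ \frac{(1+c\nu)z-c}{c-uz}\right),\qquad u=(c-1)\kappa,\quad v=c-1-au .
\end{equation}
We write $w=(c,\kappa,\nu,S)$, and measure the distance to $Q_c$ by
$$d(\zeta)=\|S\|+|\nu|+\dist((a,\kappa),Q_c).$$

A $B$-bounded pair with small $\|S\|$ is $O(\|S\|)$-close to \eqref{osc} in $C^2$ on its intervals. Here the supremum over the real intervals suffices. To see this, note that $y=(\eta')^{-1/2}$ solves $y''=-\frac12(S\eta)y$, and likewise for $\xi$. So both maps are $O(\|S\|)$-close to their osculating M\"obius maps at $0$. Write the one for $\eta$ as $(a+\gamma z)/(1-\tilde vz)$. Up to errors $O(\|S\|)$, the last two conditions in \eqref{pair} read
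\begin{equation}\label{jets}
(1+\tilde v)^2=(c-au)^2,\qquad \frac{a-\gamma}{1+\tilde v}=\frac{a+ca\nu-c}{c-au}.
\end{equation}
They give $\tilde v=v$ and $\gamma=c(1-a\nu)$, up to the same errors. Computing the $2$-jet of $\hat\xi$, we obtain
\begin{equation}\label{rec}
\hat\kappa=a(1-a\kappa)+O(\|S\|),\qquad\hat\nu=-ca\nu+O(\|S\|).
\end{equation}

Conversely, $(a,w)$ are holomorphic coordinates near $Q_c$. Let $U\supset[-1,0]$ be a union of small discs centered on $[-1,0]$. Let $V$ be a similar neighborhood of an interval $[0,a^0]$, where $a^0$ is at most slightly larger than $c$. Take complex data $(a,w)$ close to $Q_c$, with $a\in V$ and with $S$ bounded and holomorphic on $U\sqcup V$. The linear equation above determines $\xi$ on $V$ from $w$. It determines $\eta$ on $U$ up to a M\"obius map, which is then fixed by \eqref{pair} and the implicit function theorem, because \eqref{jets} is non-degenerate in $(\tilde v,\gamma)$.

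We obtain a unique pair close to \eqref{osc}. It depends holomorphically on $(a,w)$ with uniform bounds, also at $a=0$. The same is true of $\hat\kappa$ and $\hat\nu$. The real data with fixed $c$ form the chart of $\cB_c$.

For real data, both maps are increasing on the real parts of $U$ and $V$. There $\partial_a\xi=0$, and $\partial_a\eta\ge1/C$ by Proposition~\ref{basic}. As in the proof of Proposition~\ref{compare}, two real pairs $(a,w)$ and $(\tilde a,w)$ with $a<\tilde a$ therefore satisfy
\begin{equation}\label{mono}
\tilde P_n(0)-P_n(0)\ge(\tilde a-a)/C .
\end{equation}
This holds for any word $P_n$, $n\geq0$, along which both orbits of $0$ stay in the domains.

\subsection*{Convergence to the horseshoe.}
We need a uniform version, for analytic pairs, of the convergence theorem of \cite{KKo2}.

\begin{prop}\label{attract}
Given $B$ and $\delta_0>0$, there are $C$, $\lambda<1$ and $\delta_1>0$ with the following property. Let $\zeta$ be a pair with an irrational rotation number $\rho$ which is holomorphic and $B$-bounded, with $\|S\|\le B$, in the $\delta_0$-neighborhoods of its intervals. Then each $\zeta_n$ is holomorphic in the $\delta_1$-neighborhoods of its intervals, and the bounds for the branches in Proposition~\ref{real} hold there. Moreover, there is $\zeta^*\in L_{c,\rho}$ such that
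$$\|S_n\|+|\nu_n|+|a_n-a^*_n|+|\kappa_n-\kappa_n^*|\le C\lambda^nd(\zeta).$$
\end{prop}

\begin{proof}
Let $x$ be a point of an interval of $\zeta_n$. By induction along the word, each branch is defined on the disc $D(x,\delta_1)$ and satisfies $|\phi'|\le2|\phi'(x)|$ there. Indeed, the variation of $\log\phi'$ on this disc is at most $C\delta_1\sum|\phi'(x)|$, summed over the preceding branches, and this is small with $\delta_1$. The chain rule gives
\begin{equation}\label{schw}
S_n=\sum_\phi(S\circ\phi)\,(\phi')^2 ,
\end{equation}
so $\|S_n\|\le C\lambda^n\|S\|$.

Write $\eps_n$ for any quantity which is $O(\lambda^nd(\zeta))$, allowing $\lambda<1$ to increase finitely many times. All coordinates of $\zeta_n$ are bounded, so we may argue as if the errors were small. By \eqref{rec} and \eqref{twostep}, $\nu_n=\eps_n$. The numbers $s_n=1-a_n\kappa_n$ satisfy
$$\kappa_{n+1}=a_ns_n+\eps_n,\qquad s_{n+1}=1-a_na_{n+1}s_n+\eps_n .$$
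By \eqref{twostep}, $\dist(s_n,[0,1])=\eps_n$. The inequality $\eta_n(-1)\le0$ gives $a_n\le c_n+\eps_n$. Hence $\zeta_n$ is $\eps_n$-close to a M\"obius pair $(\bar a_n,\bar\kappa_n)\in Q_{c_n}$.

Compare $\zeta_n$ with the point of $L_{c_n,\rho_n}$ over $\bar\kappa_n$. Since $\partial_aF\asymp1$ and $\partial_aG=0$, Proposition~\ref{compare} gives $\bar a_n=\psi_{c_n,\rho_n}(\bar\kappa_n)+\eps_n$. Thus $(\bar\kappa_n)$ is an orbit, up to errors $\eps_n$, of the maps induced by $\cR$ between the curves $L_{c_n,\rho_n}$. By Proposition~\ref{curves}, a composition of $k$ of these maps is $C2^{-k}$-Lipschitz. Take $\kappa_0^*=\bar\kappa_0$ and sum the errors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\zeta\in\cA_c$. A branch on $[0,a_n]$ is $z\mapsto-a_{n-1}z$ followed by a branch on $[-1,0]$. Since $a_{n-1}c_n\le1$, it extends to a neighborhood of $[0,c_n]$ with the same estimates. For small $\delta$ and large even $N$, the $N$-step branches thus map the $\delta$-neighborhoods of $[-1,0]$ and $[0,c]$ into the $\delta/2$-neighborhoods. So $\cR^N$ is defined and analytic near $\zeta$.

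Consider a tangent vector $(\dot a,\dot\kappa,\dot\nu,\dot S)$ at $\zeta$ whose last three components have norm at most $1$. Since $S=0$ at $\zeta$, formula \eqref{schw} gives $\dot S_n=\sum(\dot S\circ\phi)(\phi')^2$. This is $O(\lambda^n)$ on the real intervals for all $n$, and on the $\delta$-neighborhoods for $n\ge N$. By \eqref{rec}, $\dot\nu_n=O(\theta^n)$ for some $\theta\in(\max(\lambda,1/2),1)$. By \eqref{rec} and the last claim of Proposition~\ref{expand}, the sequence $(\dot a_n,\dot\kappa_n)$ solves \eqref{lin} with $g_n,h_n=O(\theta^n)$. These terms depend linearly on $(\dot\nu,\dot S)$ alone.

Proposition~\ref{linear} now provides exactly one value of $\dot a$ for which the orbit of the vector is bounded. This value is a linear functional of $(\dot\kappa,\dot\nu,\dot S)$ of norm at most $C$, and the orbit is $O(\theta^n)$. The graph of this functional is an invariant, uniformly contracted hyperplane. It meets the M\"obius plane in $E^s$, so it is uniformly transverse to $E^u$.
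\end{proof}

\section{Constructing the stable manifolds}

Fix $\delta_0$. Let $\lambda$ and $\delta_1$ be given by Proposition~\ref{attract} for pairs close to $Q_c$, and fix any $\theta\in(\lambda,1)$. We consider a {\it reference orbit} $(\zeta^0_n)_{n\ge n_0}$ of real pairs with irrational rotation numbers. We assume that $d(\zeta^0_{n_0})<\eps_*\theta^{n_0}$ on the $\delta_0$-neighborhoods. There is then a M\"obius orbit $(\zeta^*_n)$ with the same heights such that
\begin{equation}\label{close}
\|S^0_n\|+|\nu^0_n|+|a^0_n-a_n^*|+|\kappa^0_n-\kappa_n^*|\le C\eps_*\theta^n .
\end{equation}
The small number $\eps_*$ and the large number $n_0$ are chosen last. The constants in Propositions~\ref{step} and~\ref{block} depend neither on them nor on the orbit.

For a point $y$ of an interval of $\zeta_n^0$, put
$$\omega_n(y)=\sup\theta^{-k}|\phi'(x)|,$$
where the supremum is over $k\ge0$, the $k$-step branches $\phi$ of $\zeta_n^0$, and the points $x$ with $\phi(x)=y$. Then $1\le\omega_n\le C$, and each one-step branch satisfies $|\phi'(x)|\,\omega_{n+1}(x)\le\theta\,\omega_n(\phi(x))$.

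Let $U_n$ and $V_n$ be the unions of the discs $D(y,\delta\omega_n(y))$ over $y\in[-1,0]$ and $y\in[0,a^0_n]$ respectively. Fix $\delta\ll\delta_1$ so small that the distortion of the branches on these discs is negligible. The one-step branches of $\zeta_n^0$ then map $U_{n+1},V_{n+1}$ into $U_n,V_n$, at distance at least $(1-\theta)\delta/2$ from the boundary. At level $n$ we use the coordinates $(a,w)$ on $(U_n,V_n)$.

We will use two standard facts. First, in the implicit function theorem for a bounded holomorphic equation on a Banach ball, the size of the domain and the Lipschitz constant of the solution depend only on the radius, the bound, and the norm of the inverse of the partial derivative. Second, a holomorphic map of a disc into the concentric disc of half the radius has a unique fixed point, which depends holomorphically on parameters. By uniqueness, all solutions below are real for real data.

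\subsection*{One step of renormalization.}
We describe $\cR$ implicitly, in the manner of \cite{PY}. We prescribe $w$ and the new unstable coordinate $\hat a$, and solve for $a$ and $\hat w$. Fix a level and omit its index. Let $r$ be its height. Put $h=r$ if $c^0<1$, and $h=1$ if $c^0>1$.

\begin{prop}\label{step}
There are $\eps,\beta,C>0$, independent of $r$, such that on the set $\Pi$ given by
$$|\hat a-\hat a^0|<\eps,\qquad (1+h\|S^0\|)\,\|w-w^0\|+h\|S-S^0\|<\eps$$
there is a holomorphic map $(\hat a,w)\mapsto(a,\hat w)=(\sA,\sW)$, bounded by $C$, with the following properties.
\begin{itemize}
\item Its value at the center is $(a^0,\hat w^0)$.
\item The one-step branches of $(a,w)$ map $\hat U,\hat V$ into $U,V$, and formula \eqref{ren} sends $(a,w)$ to $(\hat a,\hat w)$.
\item We have $\|\hat S\|\le C\|S\|$. If $c^0<1$, then $|a|\le Ce^{-\beta r}$.
\end{itemize}
\end{prop}

\begin{proof}
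We first find a holomorphic function $a=\sA(\hat a,w)\ne0$ for which the orbit $x_j=\eta^j(-1)$ satisfies
\begin{equation}\label{orbit}
x_r=-a\hat a,\qquad\sum_{j=0}^r|\ell_j|\le C,\qquad\text{where }\ell_j=x_{j+1}-x_j .
\end{equation}
There are three cases. The threshold for a height to be large is chosen first, and $\eps$ afterwards.

\smallskip\noindent{\it Bounded height.}
Here $a^0\ge1/C$, and $\partial_a(\eta^r(-1)+a\hat a)\ge1/C$ at the center. The implicit function theorem applies.

\smallskip\noindent{\it Large height, $c^0>1$.}
For $a=0$ we have $F(-1/2)<-1/2$. A finite height therefore forces $a^0\ge1/C$. So the function $g=\eta^0-\id$ is at least $1/C$ at both ends of $[-1,0]$, while its minimum $\mu^0$ lies in $(0,1/r]$. Since $\eta^0$ is $C^2$-close to a convex M\"obius map, $g''\ge1/C$, and the minimum is attained at a definite distance from the ends.

For nearby complex $(a,w)$, let $p$ be the critical point of $\eta-\id$, and write
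$$\eta(p+y)=p+y+\mu+y^2k(y).$$
Since $\partial_a\mu=\partial_a\eta(p)$, we may use $(\mu,w)$ as coordinates on a ball of uniform size.

Put $y_j=x_j-p$, $d_j=1+\min(j,r-j)$, and $D_j=((\eta^0)^j)'(-1)$. We have $g\asymp\mu^0+y^2$, and each step of the real orbit contributes an amount comparable to $1$ to $\int dx/g$. Integrating gives the estimates of Yoccoz's lemma (cf.\ \cite{dFdM}):
$$\mu^0\asymp r^{-2},\qquad |y^0_j|\le C/d_j,\qquad D_j\asymp\ell_j^0\asymp d_j^{-2}.$$

We look for $\mu=\mu^0(1+e)$ and $y_j=y_j^0+e_j$, and give the unknowns the norm
$$\max\Big(|e|,\ \max_jd_j|e_j|,\ \max_jd_j^2|e_{j+1}-e_j|\Big).$$
The equations are $y_0+p+1=0$, $y_r+p+a\hat a=0$, and
$$d_j^2\big(y_{j+1}-y_j-\mu-y_j^2k(y_j)\big)=0,\qquad0\le j<r.$$
Their left sides are holomorphic and bounded on a ball of uniform size. The dependence of $p$, $a$ and $k$ on $\mu$ contributes an operator of norm $O(r^{-2})$ to the linearization in the unknowns. It therefore suffices to solve
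$$e_{j+1}=(\eta^0)'(x_j^0)\,e_j+\mu^0e+b_j$$
with uniform bounds, when $|e_0|,|e_r|\le1$ and $|b_j|\le d_j^{-2}$ are given. Rewrite this as
$$\frac{e_{j+1}}{D_{j+1}}-\frac{e_j}{D_j}=\frac{\mu^0}{D_{j+1}}\,e+\frac{b_j}{D_{j+1}} .$$
The last term is bounded. The coefficients of $e$ are positive and bounded, and their sum is comparable to $r$. Summing over all $j$ determines $e$ and gives $|e|\le C$. Summing from the nearer end gives $|e_j|\le Cd_jD_j\le C/d_j$. Since $|(\eta^0)'(x_j^0)-1|\le C/d_j$, we also get $|e_{j+1}-e_j|\le Cd_j^{-2}$. The implicit function theorem yields a solution with $|\ell_j|\le Cd_j^{-2}$.

\smallskip\noindent{\it Large height, $c^0<1$.}
Now $F$ is concave, so $F-\id\ge a/C$ on $[-1,0]$. Hence $a^0\le C(\eps_*+1/r)$ is small. For small complex $a$, the map $\eta$ is close to $cz/(1+(1-c)z)$. It has a repelling fixed point near $-1$ and an attracting one near $0$, with multipliers $\mu_+\approx1/c$ and $\mu_-\approx c$.

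Fix a compact interval $J\subset(-1,0)$ whose interior contains a fundamental domain of this M\"obius map. Let $\varphi_+$ and $\varphi_-$ be the Koenigs coordinates of $\eta$, with derivatives $1$ and $-1$ at the respective fixed points. They are defined near $[-1,\max J]$ and $[\min J,0]$, depend holomorphically on $(a,w)$, and are close to $-(1+z)/z$ and $-z/(1+z)$.

When $a=0$, the fixed points are exactly $-1$ and $0$, by \eqref{pair}. Hence
$$\varphi_+(-1)=ak_+,\qquad\varphi_-(-a\hat a)=ak_-$$
with holomorphic $k_\pm$. These are bounded away from zero, since at $a=0$
\begin{equation}\label{kpm}
k_+=\frac{\xi'(0)}{\mu_+-1},\qquad k_-=\hat a+\frac1{1-\mu_-}.
\end{equation}
Choose $m$ with $x_m^0\in J$, and take $y=x_m$ as an additional unknown. The orbit goes from $-1$ through $y$ to $-a\hat a$ provided that
\begin{align}
a&=\mu_+^{-m}\varphi_+(y)/k_+,\label{K1}\\
\log\frac{k_-\varphi_+(y)}{k_+\varphi_-(y)}&=m\log(\mu_+\mu_-)+(r-2m)\log\mu_- .\label{K2}
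\end{align}
The reference pair satisfies these equations. The function $\log(\mu_+\mu_-)$ vanishes when $S=0$, because the two multipliers of a M\"obius map are reciprocal. Hence \eqref{K2} gives $|r-2m|\le C(1+r\|S^0\|)$, and in particular $m\asymp r$. Choose $\beta>0$ so that $|\mu_+|^{-m}\le e^{-2\beta r}$ for all nearby data.

Let $|a|<e^{-\beta r}$ and $(\hat a,w)\in\Pi$. The right side of \eqref{K2} differs from its central value by at most
$$Cr\|S-S^0\|+C(1+r\|S^0\|)(|a-a^0|+\|w-w^0\|)\le C\eps+Cre^{-\beta r}.$$
The $y$-derivative of the left side is bounded away from zero. So \eqref{K2} determines $y$ near $x_m^0$ as a holomorphic function of $(a,\hat a,w)$. The right side of \eqref{K1} then maps the disc $|a|<e^{-\beta r}$ into the disc of radius $Ce^{-2\beta r}$. Its fixed point is $\sA$. The point $y$ is close to $J$, so its backward and forward orbits stay in $U$ and converge geometrically to the two fixed points. This proves \eqref{orbit}.

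\smallskip\noindent{\it The new pair.}
The set $\Pi$ is a ball for a suitable norm. By the Schwarz lemma, after reducing $\eps$ we may assume that
$$|a-a^0|+\|w-w^0\|+\sum_j|\ell_j-\ell_j^0|\le\eps',$$
where $\eps'$ is as small as we wish. For $z\in\hat U$ and $j\le r$, put $\phi_j=\eta^j\circ\xi(-az)$ and $\pi_j=(\phi_j-x_j)/\ell_j$. With brackets denoting divided differences,
$$\pi_0=-z\,\frac{\xi[0,-az]}{\xi[0,a]},\qquad
\pi_{j+1}=\pi_j+\ell_j\pi_j(\pi_j-1)\frac{\eta[x_j,x_{j+1},\phi_j]}{\eta[x_j,x_{j+1}]}.$$
The functions $\pi_j^0$ are bounded, by bounded distortion. Suppose that $|\pi_j-\pi_j^0|\le1$ and $|\phi_j-\phi_j^0|\le(1-\theta)\delta/4$. Then
$$|\pi_{j+1}-\pi_{j+1}^0|\le(1+C|\ell_j|)\,|\pi_j-\pi^0_j|+C|\ell_j-\ell_j^0|+C\eps'|\ell_j| .$$
By induction and \eqref{orbit}, we get $|\pi_j-\pi^0_j|+|\phi_j-\phi_j^0|\le C\eps'$ for all $j\le r$. So the branches map into the required domains.

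Next, $\pi'_{j+1}=(1+O(|\ell_j|))\pi_j'$, so $|\phi'_j|\le C|\ell_j|$. By \eqref{schw}, $\|\hat S\|\le C\|S\|$. Finally,
$$\hat\eta=\hat a-\frac{\ell_r}a\,\pi_r,\qquad \frac{\ell_r}a=1+\hat a(1-\eta[0,x_r]).$$
Thus the new pair is close to $\hat\zeta^0$. It satisfies \eqref{pair}, so it is the pair determined by its coordinates $(\hat a,\hat w)$.
\end{proof}

\subsection*{Blocks of ordinary levels.}
Call a level $n$ {\it exceptional} if $c_n^0<1$ and $r_n>\theta^{-n}$, and {\it ordinary} otherwise. We measure increments of $w$ at level $n$ by
$$\|w\|_n=\max(|c|,|\kappa|,|\nu|,\theta^{-n}\|S\|).$$
At an ordinary level, \eqref{close} shows that $\Pi$ contains a ball of uniform size in this norm. On this ball $\sW$ is uniformly bounded in the norm of the next level.

\begin{prop}\label{block}
There are $\eps_0$ and $C_0$ with the following property. Let $n_0\le m<n\le\infty$, and suppose that all levels in $[m,n)$ are ordinary. Prescribe $w_m$, and also $a_n$ if $n<\infty$, within $\eps_0$ of their reference values. Then the system
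\begin{equation}\label{system}
a_k=\sA_k(a_{k+1},w_k),\qquad w_{k+1}=\sW_k(a_{k+1},w_k),\qquad m\le k<n,
\end{equation}
has a solution which is holomorphic in the data and equals the reference orbit at the center. It is $C_0$-Lipschitz for the supremum of the norms of the levels.
\end{prop}

\begin{proof}
We treat $c_k=c_m^{\pm1}$ as parameters rather than unknowns. The system is then a bounded holomorphic equation on a ball of uniform size in a space of bounded sequences. By \eqref{close}, the M\"obius orbit lies within $C\eps_*$ of the center. It solves \eqref{system}, because by \eqref{mono} the real equation $\eta^r(-1)+a\hat a=0$ has at most one solution $a$ when $\hat a>0$. By the Cauchy estimates, it suffices to invert the linearization at the M\"obius orbit with a uniform bound.

This linearization is triangular. The equations for $\dot S_k$ involve no other unknowns. By \eqref{schw} and Proposition~\ref{attract}, their propagator over $j$ levels has weighted norm at most $C(\lambda/\theta)^j$. Next, $\dot\nu_k$ is found from \eqref{rec}, whose propagator decays by \eqref{twostep}. Finally, $(\dot a_k,\dot\kappa_k)$ is found from Proposition~\ref{linear}, applied with weight $1$.
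\end{proof}

\subsection*{Smoothness.}
Work at level $n_0$, in the chart on the $\delta_0$-neighborhoods. By monotonicity in $a$ and Proposition~\ref{compare}, the real pairs near $\zeta^0_{n_0}$ with its rotation number form a continuous graph $a=\psi(w)$.

\begin{prop}\label{local}
The function $\psi$ is $C^\infty$ near $w^0_{n_0}$ if there are infinitely many exceptional levels. It is analytic if there are none.
\end{prop}

\begin{proof}
Suppose there are no exceptional levels. Proposition~\ref{block} with $n=\infty$ gives a holomorphic function $a_{n_0}=\Psi(w)$. For real $w$ near the center, the products $|a_ka_{k+1}|$ along the solution stay below a constant less than $1$. So the values $P_n(0)$ tend to $0$ for the pair $(\Psi(w),w)$, as they do for $(\psi(w),w)$. By \eqref{mono}, $\psi=\Psi$.

Now let $n_1<n_2<\cdots$ be the exceptional levels, and put $R_k=r_{n_k}$. These heights are large, and tend to infinity. Fix $\eps_1\le\eps_0$ with $4C_0\eps_1<\eps$. We construct, by induction on $k$, a holomorphic solution of \eqref{system} for the levels in $[n_0,n_k)$. It is parametrized by $(\alpha,w)=(a_{n_k},w_{n_0})$ in the domain
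$$|\alpha-a^0_{n_k}|<\eps_1,\qquad\|w-w^0_{n_0}\|_{n_0}<\varrho_k,$$
it passes through the reference orbit, and $\|w_{n_k}-w^0_{n_k}\|_{n_k}\le2C_0\eps_1$. For $k=1$ we take $\varrho_1=\eps_1$ and use Proposition~\ref{block}. If $n_1=n_0$, there is nothing to solve.

For the induction step, write $n=n_k$, and put $\varrho_{k+1}=\varrho_k/(CR_k)$ with $C$ large. Restrict $w$ to the ball of this radius. Restrict $\alpha$ to the disc about $0$ whose radius is twice the bound $Ce^{-\beta R_k}$ of Proposition~\ref{step}. By the Schwarz lemma, $(\hat a,w_n(\alpha,w))\in\Pi$ whenever $|\hat a-a^0_{n+1}|<\eps$. The equation
$$\alpha=\sA_n(\hat a,w_n(\alpha,w))$$
therefore has a unique solution $\alpha(\hat a,w)$. This defines $w_{n+1}(\hat a,w)$, and
$$\|w_{n+1}-w^0_{n+1}\|_{n+1}\le C(\eps_*+1/R_k)<\eps_1 .$$
Indeed, $\hat c,\hat\kappa,\hat\nu$ are Lipschitz functions of $(a,w)$, and the Schwarzians are estimated by $\|\hat S\|\le C\|S\|$ and \eqref{close}.

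Apply Proposition~\ref{block} to the levels in $[n+1,n_{k+1})$, with the data $w_{n+1}(\hat a,w)$ and $a_{n_{k+1}}=\alpha'$, where $|\alpha'-a^0_{n_{k+1}}|<\eps_1$. It returns a value of $a_{n+1}$ within $2C_0\eps_1<\eps/2$ of $a^0_{n+1}$. There is thus a unique $\hat a=\hat a(\alpha',w)$ for which this value equals $\hat a$. This completes the induction step.

Let $\Psi_k(\alpha,w)$ be the coordinate $a_{n_0}$ of the $k$-th solution. Put $\psi_k(w)=\Psi_k(0,w)$ and $E_k=\sup|\Psi_k-\psi_k|$. The function $\Psi_{k+1}$ is obtained from $\Psi_k$ by substituting a value of $\alpha$ with $|\alpha|\le Ce^{-\beta R_k}$. By the Schwarz lemma, both $E_{k+1}$ and $\sup|\psi_{k+1}-\psi_k|$ are at most $Ce^{-\beta R_k}E_k$. The Cauchy estimates now give, for every $j\ge0$,
\begin{equation}\label{sum}
\|D^j(\psi_{k+1}-\psi_k)(w^0_{n_0})\|\le C(j,n_0)\prod_{i\le k}C^{j+1}R_i^{\,j}e^{-\beta R_i}.
\end{equation}
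The right side is summable in $k$, since $R_i\to\infty$. Also, $|\psi-\psi_k|\le E_k\to0$ at $w_{n_0}^0$.

Finally, let $\cW$ be a real ball about $w^0_{n_0}$ on which $d(\psi(w),w)<\eps_*\theta^{n_0}$. Each of these pairs can serve as the start of a reference orbit, with the same constants and the same exceptional levels. For real $w$, the number $a=\psi_k(w)$ solves $P_{n_k-n_0}(0)=0$ for the pair $(a,w)$. By \eqref{mono}, the germs $\psi_k$ obtained from different reference orbits agree. They define an analytic function on $\cW$, and \eqref{sum} holds at every point of $\cW$. Hence $\psi=\lim\psi_k$ is $C^\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thmA}]
Take a M\"obius reference orbit, and restrict to the invariant subspace $S=0$, $\nu=0$. In this subspace $\Pi$ has uniform size at every level. So Proposition~\ref{block} and the first paragraph of the last proof apply with no condition on the heights.
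\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Apply Proposition~\ref{attract} to $\zeta_{t_0,s_0}$. Let $\delta_0$ in this section be smaller than the width of the neighborhoods it provides, and let $\theta$ exceed its rate. For large $n_0$, the renormalizations of $\zeta_{t_0,s_0}$ form a reference orbit. If there are only finitely many exceptional levels, as happens under \eqref{arith}, we take $n_0$ beyond all of them. Near $(t_0,s_0)$, our set is the zero set of
$$\Phi(t,s)=a_{n_0}(t,s)-\psi(w_{n_0}(t,s)).$$
By Proposition~\ref{local}, it remains to show that $\partial_t\Phi(t_0,s_0)\ne0$.

If this derivative vanishes, then $\cR^{n_0}\zeta_{t,s_0}$ is within $o(t-t_0)$ of a pair with rotation number $\rho_{n_0}$. On the other hand, $\partial_tP_{n_0}>0$ and $\partial_tP_{n_0-1}>0$. Rescale these two words by the factor used at $t_0$. The result is linearly conjugate to $\cR^{n_0}\zeta_{t,s_0}$. Both of its maps differ from those at $t_0$ by at least $|t-t_0|/C$, with the same sign. This property survives a perturbation of size $o(t-t_0)$, which contradicts Proposition~\ref{compare}.

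Along an orbit in $\cA_c$, the tangent hyperplanes to our hypersurfaces in $\cB_c$ form an invariant family. They have uniformly bounded slopes by Proposition~\ref{compare}, and they contain the lines $E^s$ by Proposition~\ref{curves}. For a vector in such a hyperplane, the quantity $Z_n$ from the proof of Proposition~\ref{linear} is therefore $O(|\dot\nu_n|+\|\dot S_n\|)$, and tends to zero along the orbit of $\cR^N$. For a vector outside the stable bundle it is unbounded. So the two hyperplanes coincide.
\end{proof}

\section{Failure of analyticity}

The term $m\log(\mu_+\mu_-)$ in \eqref{K2} makes the middle of a long orbit move at a speed of order $r$. A mismatch of multipliers also underlies the non-rigidity examples of \cite{KKo1}. We show that it produces oscillations which are incompatible with a uniform domain of analyticity.

\begin{proof}[Proof of Theorem~\ref{thmD}]
Fix a ball about a point $f_0\in\cE_c$, and a number $K$. Let $E$ be the set of irrational $\rho$ for which $T_\rho$ extends holomorphically to the corresponding complex ball, with $|T_\rho|\le K$. By separability, countably many such sets cover all $\rho$ for which $T_\rho$ is analytic somewhere. It suffices to show that $E$ is nowhere dense. Suppose that it is dense in an interval.

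\smallskip\noindent{\it Passing to rational rotation numbers.}
Choose a large $N$ with $c_N<1$, and heights $r_0,\dots,r_{N-1}$, so that all numbers beginning with these heights lie in this interval. Proposition~\ref{attract} is uniform in $\rho$ and in $f$ near $f_0$. Hence all renormalizations of $f+T_\rho(f)$ of level $n\geq N$ are close to $Q_{c_n}$.

Let $T^\infty(f)$ and $T^r(f)$ be the unique values of $t$ for which the lift $f+t$ satisfies, respectively,
$$P_N(0)=0\qquad\text{and}\qquad P_N^r\circ P_{N-1}(0)=0 .$$
If $r_N\to\infty$, then $a_N\to0$ by Proposition~\ref{step}, so $T_\rho\to T^\infty$. If $r_N=r-1$, $r_{N+1}=1$ and $r_{N+2}\to\infty$, then $a_{N+2}\to0$, so $T_\rho\to T^r$. These limits can be taken within $E$. By Vitali's theorem, on each real line near $f_0$ the functions $T^r$ and $T^\infty$ extend to a complex disc of fixed radius, with the bound $K$.

\smallskip\noindent{\it Asymptotics of $T^r$.}
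At $t=T^\infty(f)$ we have $a_N=0$ and $\partial_ta_N\neq0$. So $t-T^\infty(f)=\tau(f)a_N+O(a_N^2)$ with $\tau\ne0$. Consider the Koenigs coordinates of $\eta_N$ at $t=T^\infty(f)$, and the constants \eqref{kpm} with $\hat a=0$. Put
$$l_\pm=|\log\mu_\pm|,\qquad\Phi_\pm=\pm\frac1{l_\pm}\log\frac{\varphi_\pm}{k_\pm},\qquad\chi=\frac{l_-}{l_++l_-}.$$
Both $\Phi_\pm$ extend to increasing diffeomorphisms $(-1,0)\to\RR$ which conjugate $\eta_N$ to the unit translation. The transition map $M=\Phi_-\circ\Phi_+^{-1}$, known as the Mather invariant, commutes with this translation. So does $\Theta=\chi M+(1-\chi)\id$. Hence the function
$$H_f(x)=\exp\big(l_+(\Theta^{-1}(x)-x)\big)$$
has period $1$.

At $t=T^r(f)$, the number $a=a_N$ is exponentially small in $r$, and satisfies \eqref{K1} and \eqref{K2} with $\hat a=0$. Replacing all coefficients by their values at $a=0$ causes errors $O(ra)$. With $X=l_+^{-1}\log a$, we obtain
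$$\Phi_+(y)=m+X+o(1),\qquad\Phi_-(y)=m-r-\frac{l_+}{l_-}X+o(1).$$
Thus $\Theta(X)=-r\chi+o(1)$. Writing $b=l_+\chi$, we conclude that
\begin{equation}\label{asym}
e^{rb(f)}\big(T^r(f)-T^\infty(f)\big)=\tau(f)\,H_f(-r\chi(f))+o(1),
\end{equation}
uniformly for real $f$ near $f_0$.

The definitions of $\chi$ and $H_f$ make sense on a small convex $C^3$-neighborhood $\cN$ of $f_0$ in the space of $C^3$ maps of $[-1,0]$ satisfying \eqref{E}. The limits defining the Koenigs coordinates converge uniformly, so $\chi$ and $H_f$ depend continuously on $f\in\cN$. They are analytic along segments in the convex set $\cN\cap\cE_c$, which is dense in $\cN$.

The function $\chi$ is not constant on $\cN$. Indeed, we may change the derivative of $f$ at a point of the periodic orbit of $0$ other than $0$, without moving the orbit. This multiplies $\mu_+$ and $\mu_-$ by the same factor, and so changes $\chi$. By density and analyticity, $\chi$ is not constant near $f_0$ in $\cE_c$. Choose a small ball $\cO\subset\cE_c$ close to $f_0$, and a tangent vector $h$, such that $\chi'=D\chi(f)h$ is bounded away from zero on $\cO$.

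\smallskip\noindent{\it The functions $H_f$ are trigonometric polynomials.}
For $f\in\cO$, let $\Gamma_r(z)$ be the left side of \eqref{asym} evaluated at $f+zh$. It is holomorphic in a fixed disc and bounded there by $e^{Cr}$. On the real diameter it is bounded by $C$. The two-constants theorem gives
$$|\Gamma_r(z)|\le Ce^{Cr|\operatorname{Im}z|}$$
on the disc of half the radius. So the functions $\Gamma_r(x/r)$ form a normal family in the plane.

Pass to a subsequence along which $-r\chi(f)$ converges modulo $1$ to some $x_0$. By \eqref{asym}, the limit for real $x$ is $\tau(f)H_f(x_0-\chi'x)$. Hence $H_f$ is entire, and $|H_f(x)|\le Ce^{C|\operatorname{Im}x|}$. Its Fourier coefficients therefore vanish beyond some order, which is independent of $f\in\cO$. By analytic continuation along segments and by density, they vanish for all $f\in\cN$.

\smallskip\noindent{\it The contradiction.}
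At $t=T^\infty(f_0)$, the periodic orbit of $0$ cuts the circle into $q_N$ arcs, which are permuted cyclically. Change $f_0$ by a small nonzero smooth bump, supported in a short interval inside one of these arcs. This does not change $T^\infty$, $\mu_\pm$ or $k_\pm$. It precomposes $\eta_N$ with a non-trivial diffeomorphism supported in a small part of a fundamental domain. So $M$ changes, but remains the same on an open set. The same is then true of $\Theta$ and of $H_f$. This is impossible for trigonometric polynomials.
\end{proof}

\end{document}
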